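# Plain momentum on nonconvex functions: the exact complexity is $\varepsilon^{-15/8}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For nonconvex functions with Lipschitz gradient and Hessian, gradient descent finds an $\varepsilon$-stationary point in $O(\varepsilon^{-2})$ steps. Momentum methods with restarts or negative-curvature steps achieve the optimal $O(\varepsilon^{-7/4})$. The complexity of the unmodified heavy-ball and Nesterov methods has remained open. We show that it is $\Theta(\varepsilon^{-15/8})$. The upper bound uses constant parameters and holds at an actual iterate. The lower bound holds for every deterministic, predetermined schedule of nonnegative step sizes and momenta, and for every way of averaging the iterates. We also find, up to a constant factor, the friction needed for convergence at a given step size.

## 1. Introduction

Let $\mathcal F=\mathcal F(L,M,\Delta)$ be the class of pairs $(f,x_0)$ such that $f$ is a $C^2$ function on a Euclidean space of any dimension, $\nabla f$ is $L$-Lipschitz, $\nabla^2f$ is $M$-Lipschitz, and $f(x_0)-\inf f\le\Delta$. We seek a point where $|\nabla f|\le\varepsilon$.

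The classical momentum iteration starts from $v_0=0$ and runs
$$
y_k=x_k+\gamma v_k,\qquad v_{k+1}=\beta v_k-h\nabla f(y_k),\qquad x_{k+1}=x_k+v_{k+1},\tag{1}
$$
where $0\le\gamma\le\beta$. The case $\gamma=0$ is Polyak's heavy-ball method. The case $\gamma=\beta$ is Nesterov's accelerated gradient method.

### 1.1 Previous results

For (1) and its variants without safeguards, the best known deterministic bound was $O(\varepsilon^{-2})$, the same as for gradient descent [1, 2, 3]. The best lower bound was $\Omega(\varepsilon^{-7/4})$, which Zhou [4] proved for all deterministic first-order methods.

The exponent $7/4$ is attained, sometimes up to logarithms, by adding one of the following mechanisms:

- negative-curvature exploitation (Carmon, Duchi, Hinder and Sidford [5]; Jin, Netrapalli and Jordan [6]);
- adaptive restarts (Li and Lin [7]; Marumo and Takeda [8]);
- adaptive reduction of the velocity (Ushiyama and Sato [9]);
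- adaptive step sizes (He and Jiang [10]; Liu, Zeng and Zhang [11]);
- random parameters (Hermant et al. [12]).

Jin, Netrapalli and Jordan [6] asked whether negative-curvature exploitation is necessary for their rate, or whether Nesterov's method achieves it unaided. Okamura, Marumo and Takeda [13] proved the exponent $7/4$ for averages of the heavy-ball *differential equation*. They asked whether, in discrete time, additional mechanisms are essential for beating gradient descent.

We show that (1) beats gradient descent unaided, and that it cannot reach the exponent $7/4$.

### 1.2 New results

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line. Put
$$
n=\frac{\Delta\sqrt M}{\varepsilon^{3/2}},\qquad \kappa=\frac{L}{\sqrt{M\varepsilon}}.
$$
In these units gradient descent takes $O(n\kappa)$ steps, and the optimal methods take $O(n\sqrt\kappa)$.

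**Theorem 1 (upper bound).** Let $n,\kappa\ge1$, and set
$$
\theta=\frac1{2\sqrt\kappa+18n^{1/4}},\qquad \beta=1-\theta,\qquad h=\frac{\theta^2}{\sqrt{M\varepsilon}}.
$$
For every $\gamma\in[0,\beta]$ and every $(f,x_0)\in\mathcal F$, iteration (1) satisfies $|\nabla f(y_k)|\le\varepsilon$ for some
$$
k\le C\,(n+\log\kappa)\,(\sqrt\kappa+n^{1/4}).
$$

The lower bound applies to a larger class. A *predetermined momentum method* is an iteration
$$
y_0=x_0,\qquad y_{k+1}=y_k-\sum_{j=0}^kc_{kj}\nabla f(y_j),\qquad c_{kj}\ge0.\tag{2}
$$
The coefficients are deterministic. They may depend arbitrarily on $L,M,\Delta,\varepsilon$ and the horizon, but not on $f$.

This class contains (1) with arbitrary time-varying parameters $h_k\ge0$ and $0\le\gamma_k\le\beta_k$. Indeed, each $v_k$ is a nonnegative combination of negative gradients, and
$$
y_{k+1}-y_k=(\beta_k-\gamma_k)v_k+\gamma_{k+1}v_{k+1}-h_k\nabla f(y_k).
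$$
In particular it allows arbitrarily long steps and momentum resets at scheduled times.

**Theorem 2 (lower bound).** Let $n,\kappa\ge C$ and $N\le c\,n\min\{\kappa,n^{1/4}\}$. For every method (2) there is $(f,x_0)\in\mathcal F$, in dimension at most $N+2$, such that $|\nabla f|>\varepsilon$ on the whole affine space
$$
x_0+\operatorname{span}\{\nabla f(y_0),\dots,\nabla f(y_N)\}.
$$

Let $N^*$ be the least $N$ for which some method (2) guarantees $\min_{k\le N}|\nabla f(y_k)|\le\varepsilon$ on $\mathcal F$.

**Corollary 3.** If $\kappa\ge C$ and $n\ge C\log\kappa$, then, up to absolute constants,
$$
N^*\asymp\min\left\{\frac{L\Delta}{\varepsilon^2},\ \ \frac{\Delta L^{1/2}M^{1/4}}{\varepsilon^{7/4}}+\frac{\Delta^{5/4}M^{5/8}}{\varepsilon^{15/8}}\right\}.
$$
In particular, $N^*\asymp\Delta^{5/4}M^{5/8}\varepsilon^{-15/8}$ for all small $\varepsilon$. The heavy-ball and Nesterov methods with constant parameters both attain this bound.

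*Proof.* The right side equals $n\min\{\kappa,\sqrt\kappa+n^{1/4}\}$. The upper bound follows from Theorem 1 and gradient descent. For the lower bound, combine Theorem 2 with the main theorem of [4]: if $n,\kappa\ge C$, every deterministic first-order method needs at least $cn\sqrt\kappa$ queries on $\mathcal F$. For small $\varepsilon$ we have $\sqrt\kappa\le n^{1/4}\le\kappa$, so the last two assertions do not use [4]. ∎

As $\varepsilon\to0$, Theorem 1 uses $1-\beta\asymp\varepsilon^{3/8}$ and a step size $h\asymp\varepsilon^{1/4}$, far below $1/L$. The next theorem explains this choice.

**Theorem 4 (the momentum threshold).** Let $0<h\le1/L$ and $\ell=\min\{L,\,M\sqrt{h\Delta}\}$.

(a) If $hL\le1/3$, $\beta\ge1/2$ and $1-\beta\ge300h\ell$, then (1) satisfies $\nabla f(y_k)\to0$ for every $(f,x_0)\in\mathcal F$.

(b) There is $\varepsilon_0=\varepsilon_0(L,M,\Delta,h)>0$ with the following property. Suppose that $0\le1-\beta\le ch\ell$, or that (1) is run with Nesterov's schedule $\gamma_k=\beta_k=k/(k+3)$. Then for some $(f,x_0)\in\mathcal F$ on $\mathbb R^2$, all iterates lie on a line on which $|\nabla f|>\varepsilon_0$.

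These results answer the question in [6]. That algorithm adds a random perturbation only when $|\nabla f(x_k)|\le\varepsilon$, which does not happen on our instances. With its negative-curvature step deleted, it therefore needs $\Omega(\varepsilon^{-15/8})$ iterations under every tuning. With a fixed step size of order $1/L$ and $\beta\to1$ as $\varepsilon\to0$, as in [6], it can fail forever.

### 1.3 The idea

We start from the argument of Wen, Chen and Pong [1]. They show that a potential $f(x_k)+\alpha|x_k-x_{k-1}|^2$ decreases when the momentum is below $\sqrt{L/(L+l)}$, where $l$ bounds the curvature of the concave part of $f$. With their step size $h=1/L$, this condition reads $1-\beta\gtrsim hl$. An error bound then converts small steps into closeness to stationarity.

We add cross terms to the potential so that constant curvature of either sign costs nothing. The role of $l$ is then played by $M$ times the length of a step. The potential itself bounds that length by $C\sqrt{h\Delta}$, which gives the threshold in Theorem 4. In place of an assumed error bound, we apply the same potential to the differenced iteration.

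Related potentials appear in [6, 7], and the use of the trapezoid rule comes from [8]. The lower bound builds the function around the iterates, as in Cartis, Gould and Toint [14]. Its mechanism resembles the accelerator modes of Chirikov's standard map [15]: once the steps are long, the function can climb back up unseen between consecutive iterates.

## 2. The potential

Write $\theta=1-\beta$, and assume $1/2\le\beta<1$ and $0\le\gamma\le1$. For any sequence of vectors $(u_k)_{k\in\mathbb Z}$ define
$$
\begin{gathered}
p_k=\beta u_k-u_{k+1},\qquad d_k=u_{k+1}+\gamma(u_{k+1}-u_k),\qquad s_k=u_k+u_{k+1},\\
K_k=\frac{1+\beta}2\Big(|u_k|^2+\frac\gamma2|u_k-u_{k-1}|^2\Big)+\frac{\theta\gamma}4|s_{k-1}|^2.
\end{gathered}\tag{3}
$$

**Lemma 5.** For every $k$:

(a) $K_{k+1}-K_k+\frac\theta2|s_k|^2\le-\langle p_k,d_k+d_{k-1}\rangle$.

(b) If $|p_k-p_{k-1}|\le\frac13|d_{k-1}|+r$, then $|u_k|\le\frac12|s_k|+\frac23|s_{k-1}|+\frac r2$.

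*Proof.* (a) Put $a_k=u_{k+1}-u_k$. Then
$$
-p_k=\tfrac{1+\beta}2a_k+\tfrac\theta2s_k,\qquad
d_k+d_{k-1}=s_k+\gamma(a_k+a_{k-1})=s_k+\gamma(s_k-s_{k-1}).
$$
So the right side of (a) equals
$$
\tfrac{1+\beta}2\big(|u_{k+1}|^2-|u_k|^2+\gamma\langle a_k,a_k+a_{k-1}\rangle\big)+\tfrac\theta2\big(|s_k|^2+\gamma\langle s_k,s_k-s_{k-1}\rangle\big).
$$
Apply $\langle w,w\pm w'\rangle\ge\frac12(|w|^2-|w'|^2)$ to both inner products.

(b) We have the identities
$$
2(1+\beta)u_k=s_k+\beta s_{k-1}+p_k-p_{k-1},\qquad d_{k-1}=(1+2\gamma)u_k-\gamma s_{k-1}.
$$
They give $3|u_k|\le|s_k|+|s_{k-1}|+|u_k|+\frac13|s_{k-1}|+r$. ∎

From now on $p_k,d_k,s_k,K_k$ refer to the velocities $u_k=v_k$ of (1), extended by $v_k=0$ for $k\le0$. Put $a_k=v_{k+1}-v_k$ and $g_k=\nabla f(y_k)$. For $k\ge0$,
$$
p_k=hg_k,\qquad d_k=y_{k+1}-y_k.
$$

**Lemma 6.** Under the hypotheses of Theorem 4(a),
$$
\sup_k|v_k|^2\le4h\Delta,\qquad \sum_k|v_k|^2\le\frac{11h\Delta}\theta.
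$$

Since $hg_k=\beta v_k-v_{k+1}$, this lemma proves Theorem 4(a).

*Proof.* For $k\ge0$ define
$$
E_k=f(y_k)-\inf f-\tfrac12\langle g_k,d_{k-1}\rangle+\frac{K_k}{2h}.
$$
Then $E_0\le\Delta$.

*The potential controls the velocity.* Let $Q_k=|v_k|^2+\frac\gamma2|a_{k-1}|^2$, so that $K_k\ge\frac34Q_k$. Since $d_{k-1}=v_k+\gamma a_{k-1}$, Cauchy–Schwarz gives $|d_{k-1}|^2\le(1+2\gamma)Q_k\le3Q_k$. Also
$$
\inf f\le f(y_k-\tfrac12d_{k-1})\le f(y_k)-\tfrac12\langle g_k,d_{k-1}\rangle+\tfrac L8|d_{k-1}|^2.
$$
Therefore
$$
E_k\ge\frac{3(1-hL)}{8h}Q_k\ge\frac{|v_k|^2}{4h}.\tag{4}
$$

*Change in one step.* The trapezoid rule for $t\mapsto\langle\nabla f(y_k+td_k),d_k\rangle$ gives
$$
f(y_{k+1})-f(y_k)\le\tfrac12\langle g_k+g_{k+1},d_k\rangle+\min\Big\{\frac L4,\frac{M|d_k|}{12}\Big\}|d_k|^2.
$$
Combining this with Lemma 5(a),
$$
E_{k+1}-E_k\le-\frac\theta{4h}|s_k|^2+\min\Big\{\frac L4,\frac{M|d_k|}{12}\Big\}|d_k|^2.\tag{5}
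$$

*The dissipation controls the steps.* For $j\ge1$ we have $|p_j-p_{j-1}|\le hL|d_{j-1}|$. Lemma 5(b) gives $|v_j|\le\frac12|s_j|+\frac23|s_{j-1}|$, which also holds for $j=0$. Since $d_j=(1+\gamma)s_j-(1+2\gamma)v_j$, we get $|d_j|\le\frac72|s_j|+2|s_{j-1}|$. By Minkowski's inequality, for every $k$,
$$
\sum_{j=0}^k|v_j|^2\le\frac{49}{36}\sum_{j=0}^k|s_j|^2,\qquad
\sum_{j=0}^k|d_j|^2\le\frac{121}4\sum_{j=0}^k|s_j|^2.\tag{6}
$$

*Induction.* We claim that for all $k\ge0$,
$$
E_k+\frac\theta{8h}\sum_{j=0}^{k-1}|s_j|^2\le\Delta.\tag{7}
$$
This holds for $k=0$. Suppose it holds up to index $k$, and put $R=\sqrt{h\Delta}$. By (4), $|v_j|\le2R$ for $j\le k$.

For $1\le j\le k$ it follows that $|a_{j-1}|\le4R$ and $|d_{j-1}|\le6R$. The identity $a_j=\beta a_{j-1}-(p_j-p_{j-1})$ then gives $|a_j|\le6R$. Also $|a_0|=h|g_0|\le h\sqrt{2L\Delta}\le R$. Hence
$$
|d_j|=|v_j+(1+\gamma)a_j|\le14R\qquad(0\le j\le k).
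$$
For these $j$, the minimum in (5) is thus at most $\frac76\ell$. Summing (5) and using (6),
$$
E_{k+1}\le\Delta-\Big(\frac\theta{4h}-36\ell\Big)\sum_{j=0}^k|s_j|^2.
$$
Since $36\ell\le\theta/(8h)$, this proves (7) for $k+1$.

The lemma now follows from (4), (6) and (7). ∎

## 3. Proof of Theorem 1

Replace $f(x)$ by $f(\lambda x)/(\varepsilon\lambda)$, where $\lambda=\sqrt{\varepsilon/M}$. This reduces the theorem to the case
$$
M=\varepsilon=1,\qquad L=\kappa,\qquad\Delta=n,\qquad h=\theta^2.
$$
The choice of $\theta$ gives $\theta\le1/20$, $hL\le1/4$ and $300h\ell\le300\theta^3\sqrt n\le\theta$. So Lemma 6 applies and yields
$$
|v_k|^2\le4\theta^2n,\qquad h|v_k|\le\theta,\qquad\sum_k|v_k|^2\le11\theta n.\tag{8}
$$
Because $p_k=-a_k-\theta v_k$, it remains to find a time at which both $v_k$ and $a_k$ are small.

### Step 1. The differenced iteration

Let $\tilde p_k,\tilde d_k,\tilde s_k,\tilde K_k$ be the quantities (3) for the sequence $u_k=a_k$. Then $\tilde p_k=p_{k+1}-p_k$ and $\tilde d_k=d_{k+1}-d_k$. For $k\ge0$,
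$$
\tilde p_k=hA_kd_k,\qquad A_k=\int_0^1\nabla^2f(y_k+td_k)\,dt.
$$
The matrices $A_k$ are symmetric and $\|A_k\|\le L$. Comparing $A_k$ and $A_{k+1}$ with $\nabla^2f(y_{k+1})$ gives $\|A_{k+1}-A_k\|\le\frac12(|d_k|+|d_{k+1}|)$.

Set $W_k=\tilde K_k+\langle\tilde p_k,d_{k-1}\rangle$. Since $\tilde d_k+\tilde d_{k-1}=d_{k+1}-d_{k-1}$, Lemma 5(a) gives, for all $k\in\mathbb Z$,
$$
W_{k+1}-W_k+\frac\theta2|\tilde s_k|^2\le e_k:=\langle\tilde p_{k+1},d_k\rangle-\langle\tilde p_k,d_{k+1}\rangle.\tag{9}
$$
Let $\omega_k=\max_{|j-k|\le2}|v_j|$. For $k\ge0$, the symmetry of $A_k$ gives
$$
e_k=h\langle(A_{k+1}-A_k)d_{k+1},d_k\rangle\le C\theta^2\omega_k^3.
$$
Moreover $e_{-1}=(1+\gamma)|v_1|^2\le8\theta^2n$, and $e_k=0$ for $k\le-2$.

For $k\ge1$ we have $|\tilde p_k-\tilde p_{k-1}|\le\frac13|\tilde d_{k-1}|+Ch\omega_k^2$. By (8), $h^2\omega_k^4\le\theta\omega_k^3$. Lemma 5(b) therefore gives
$$
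|a_k|^2\le C\big(|\tilde s_k|^2+|\tilde s_{k-1}|^2+\theta\omega_k^3\big).\tag{10}
$$
This also holds for $k\le0$, since $a_0=\tilde s_{-1}$ and $a_k=0$ for $k<0$.

### Step 2. Localization in time

The cubic error in (9) may be large during short periods, so we sum with weights. Let $t$ be a positive integer and $\eta=c_1\theta$, where $c_1\in(0,1]$ will be fixed at the end of this step. Put
$$
\psi_k=\frac1{\cosh(\eta(k-t))},\qquad\phi_k=\psi_k^3,\qquad\phi'_k=\phi_k-\phi_{k-1}.
$$
Neighbouring values of $\psi$ differ by a factor of at most $e$. Also
$$
|\phi_k'|\le C\eta\phi_k,\qquad|\phi'_{k+1}-\phi'_k|\le C\eta^2\phi_k,\qquad|\psi_{k+1}^2-\psi_k^2|\le C\eta\psi_k^2,\qquad\sum_k\psi_k\le\frac C\eta.
$$
Define, with sums over $\mathbb Z$,
$$
V=\sum\psi_k|v_k|^2,\qquad X=\sum\phi_k|a_k|^2,\qquad Y=\sum\phi_k|v_k|^3.
$$
All weighted sums in this proof converge absolutely, because $(v_k)$ is bounded.

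Multiply (9) by $\phi_k$ and sum by parts:
$$
\frac\theta2\sum\phi_k|\tilde s_k|^2\le\sum\phi'_kW_k+C\theta^2Y+C\theta^2n\phi_0.\tag{11}
$$
Since $\tilde K_k\le C(|a_k|^2+|a_{k-1}|^2)$, we have $\sum|\phi'_k|\tilde K_k\le C\eta X$. For the other part of $W_k$, sum by parts again:
$$
\begin{aligned}
\sum\phi'_k\langle p_{k+1}-p_k,d_{k-1}\rangle
&=-\sum\langle p_{k+1},\phi'_{k+1}d_k-\phi'_kd_{k-1}\rangle\\
&\le C\sum\phi_k\big(|a_{k+1}|+\theta|v_{k+1}|\big)\big(\eta|\tilde d_{k-1}|+\eta^2|d_k|\big)\\
&\le C\eta\,(X+\theta^2V).
\end{aligned}
$$
The last line uses $|\tilde d_{k-1}|\le2|a_k|+|a_{k-1}|$, $|d_k|\le2|v_{k+1}|+|v_k|$, $\eta\le\theta$ and $\phi_k\le\psi_k$.

Inserting these bounds into (11) and using (10),
$$
X\le C\big(c_1X+\theta^2V+\theta Y+\theta n\phi_0\big),
$$
where $C$ does not depend on $c_1$. Fix $c_1$ so that $Cc_1\le1/2$. Then
$$
X\le C\big(\theta^2V+\theta Y+\theta n\phi_0\big).\tag{12}
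$$

### Step 3. The cubic term

The sequence $\psi_k^2|v_k|^2$ vanishes for $k\le0$, so it is bounded by its total variation. By Cauchy–Schwarz, writing $\psi^2=\psi^{1/2}\psi^{3/2}$,
$$
\sup_k\psi_k^2|v_k|^2\le C\sum\psi_k^2\Big(\eta|v_k|^2+|a_k|\big(|v_k|+|v_{k+1}|\big)\Big)\le C\big(\theta V+\sqrt{VX}\big).
$$
Consequently
$$
Y\le V\sup_k\psi_k|v_k|\le CV\big(\theta V+\sqrt{VX}\big)^{1/2}.\tag{13}
$$

### Step 4. Choosing the time

Let $\delta\in(0,1]$ be a small absolute constant, and let
$$
T=\big\lceil\Lambda\,\theta^{-1}\big(n+\log(1/\theta)\big)\big\rceil,\qquad \Lambda\ge1.
$$
By (8), the sum of $V$ over all centres $t$ is at most $(C/\eta)\cdot11\theta n\le Cn$. So some $t\in[T,2T)$ has $V\le Cn/T$. For this $t$ we also have $\phi_0\le8e^{-3\eta T}\le8e^{-3c_1\Lambda n}\theta^{3c_1\Lambda}$. Taking $\Lambda$ large in terms of $\delta$, we obtain
$$
V\le\delta\theta,\qquad n\phi_0\le\delta\theta^2.
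$$

Put $\xi=X/\theta^3$. Then (12) and (13) give
$$
\xi\le C\delta(1+\xi^{1/4})\le C\delta(2+\xi).
$$
For small $\delta$ this implies $\xi\le C\delta$. Hence
$$
\theta^4\sum_{k\ge0}\phi_k|g_k|^2=\sum\phi_k|p_k|^2\le2X+2\theta^2V\le C\delta\theta^3.
$$
The interval $[t,t+1/\theta]$ contains at least $1/\theta$ integers, and $\phi_k\ge(\cosh1)^{-3}$ at each of them. One of them therefore has $|g_k|^2\le C\delta$. Fix $\delta$ so small that this is at most $1$.

This index is at most $3T$. Since $\log(1/\theta)\le C(n+\log\kappa)$, Theorem 1 follows. ∎

## 4. The lower bounds

We first construct a hard function in normalized units. Write $\sigma_k=\sum_{j\le k}c_{kj}$ for the length of step $k$ of (2) under a constant unit gradient.

**Proposition 7.** There is an absolute constant $C_0$ with the following property. For every method (2), every integer $N\ge0$ and every real $m\ge1$, there are a $C^\infty$ function $F$ in dimension at most $N+2$, a starting point $y_0$, and a linear hyperplane $\Pi$ such that:

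1. $\|\nabla^2F\|\le C_0m$ and $\|\nabla^3F\|\le C_0$ everywhere;
2. $F(y_0)-\inf F\le C_0(N/m+m^4)$;
3. $y_k\in\Pi$ and $\nabla F(y_k)\in\Pi$ for $0\le k\le N$;
4. $|\nabla F|^2\ge1/2$ on $\Pi$.

If $1+\sum_{i<k}\sigma_i\ge k/m$ for all $k\ge0$, then a single function $F$ on $\mathbb R^2$ works for all $N$, and $F(y_0)-\inf F\le C_0m^4$.

*Proof.* On a separable function, (2) acts on each coordinate independently. We split time into intervals and use one coordinate to keep the gradient large during each interval.

Fix a nondecreasing $C^\infty$ function $\varphi$ with $\varphi=0$ on $(-\infty,0]$ and $\varphi=1$ on $[1,\infty)$.

**Step 1. A slope that is reached at a prescribed time.** Consider the scalar recursion
$$
z_{k+1}=z_k+\sum_{j\le k}c_{kj}\varphi(z_j).
$$
Its solutions are nondecreasing in $k$, because $c_{kj}\ge0$.

Fix an integer $\tau\ge0$. The value $z_\tau$ depends continuously on $z_0$. It is $0$ when $z_0=0$, and at least $1$ when $z_0=1$. Hence there is a solution $(z_k^\tau)_k$ with $z^\tau_\tau=1$. It satisfies $\varphi(z_k^\tau)=1$ for all $k\ge\tau$.

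For $Z\ge1$ define
$$
U_Z(z)=-\int_0^z\varphi(s)\,\varphi(Z+1-s)\,ds.
$$
Then $U_Z'=-\varphi$ on $(-\infty,Z]$ and $U_Z'=0$ on $[Z+1,\infty)$. Also $-1\le U_Z'\le0$ and $-(Z+1)\le U_Z\le0$. The derivatives of $U_Z$ of orders $1$ to $4$ are bounded independently of $Z$.

**Step 2. Splitting time.** Call $\tau\in\{0,\dots,N\}$ *fast* if
$$
z_k^\tau\ge\frac{k-\tau}m\qquad\text{for all }k\text{ with }\tau\le k\le N.
$$
Start with $\tau_0=0$. If $\tau_i$ is not fast, choose $\tau_{i+1}\in(\tau_i,N]$ such that
$$
1\le Z_i:=z^{\tau_i}_{\tau_{i+1}}<\frac{\tau_{i+1}-\tau_i}m.
$$
Since $N$ is fast, this process stops at a fast time $\tau_J$, with $J\le N$.

For $i<J$, give coordinate $i$ the function $f_i=U_{Z_i}$ and the starting value $z_0^{\tau_i}$. By monotonicity, its iterates equal $z_k^{\tau_i}$ up to time $\tau_{i+1}$. So $f_i'=-1$ at the iterates with $\tau_i\le k\le\tau_{i+1}$. Moreover,
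$$
\sum_{i<J}\inf f_i\ge-\sum_{i<J}2Z_i\ge-\frac{2N}m.\tag{14}
$$

**Step 3. One coordinate for all the remaining time.** Put
$$
\tau=\tau_J,\qquad G=2m^2,\qquad w_k=Gz_k^\tau,\qquad Z=z_N^\tau.
$$
For each $k$ with $\tau\le k<N$, pack the interval $[w_k,w_{k+1}]$ from the left with as many intervals of length $m$ as fit. Call these intervals *cells*, and let $\mathcal T$ be the set of their left endpoints. Define
$$
f_J(w)=G^2U_Z(w/G)+2Gm\sum_{t\in\mathcal T}\varphi\Big(\frac{w-t}m\Big).
$$

The second term has zero derivative outside the interiors of the cells, and in particular at $w_0,\dots,w_N$. So method (2), applied to $f_J$ from $w_0$, produces exactly $w_0,\dots,w_N$. Also $f_J'(w_k)=-G$ for $\tau\le k\le N$.

The cells have disjoint interiors, so
$$
|f_J''|\le C(1+G/m)\le Cm,\qquad|f_J'''|\le C(1/G+G/m^2)\le C.
$$

We now bound $f_J$ from below. For $w\le w_\tau=G$ we have $-G^2\le f_J(w)\le0$. Next let $w\in[w_k,w_{k+1}]$ with $\tau\le k<N$. The cells contained in $[G,w]$ have total length at least $w-G-m(k-\tau+1)$, and each contributes $2G$ times its length. Thus
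$$
\begin{aligned}
f_J(w)&\ge-Gw+2G\big(w-G-m(k-\tau+1)\big)\\
&=G\big(w-2m(k-\tau)\big)-2G^2-2Gm.
\end{aligned}
$$
Because $\tau$ is fast, $w\ge w_k\ge2m(k-\tau)$. Hence $f_J(w)\ge-3G^2$. To the right of $w_N$ the function decreases by at most a further $G^2$. Therefore
$$
\inf f_J\ge-4G^2=-16m^4.\tag{15}
$$

**Step 4. Removing small gradients from the hyperplane.** Write $x=(x^0,\dots,x^J)$, and let $P(x)=\sum_{i\le J}f_i(x^i)$. Put $\rho_i=f_i'$ for $i<J$, and $\rho_J=f_J'/G$. Each $\rho_i$ and its first three derivatives are bounded by an absolute constant. Define
$$
B(x)=\sum_{i\le J}\rho_i(x^i)^2,\qquad\chi(x)=1-\varphi\big(2B(x)-1\big).
$$
With one more coordinate $u$, set
$$
F(x,u)=P(x)+\chi(x)\sin u,\qquad\Pi=\{u=0\}.
$$
Start from the coordinate values chosen above, with $u=0$. We check the four properties.

*Property 1.* We have $|\nabla B|^2=4\sum\rho_i^2(\rho_i')^2\le CB$. The tensors $\nabla^2B$ and $\nabla^3B$ are diagonal with bounded entries, so their operator norms are at most $C$. Since $\chi$ vanishes where $B\ge1$, its first three derivatives are bounded independently of the dimension. The tensors $\nabla^2P$ and $\nabla^3P$ are also diagonal, with norms at most $Cm$ and $C$.

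*Property 2.* We have $F(y_0)\le0$. By (14) and (15), $\inf F\ge-2N/m-16m^4-1$.

*Property 3.* The intervals $[\tau_i,\tau_{i+1}]$ and $[\tau_J,N]$ cover $\{0,\dots,N\}$. By Steps 2 and 3, $B\ge1$ at each of the iterates $0,\dots,N$ of the method on $P$. At such a point $\chi=0$, so $\nabla F(x,0)=(\nabla P(x),0)$. By induction, the method on $F$ has the same iterates, with $u=0$.

*Property 4.* On $\Pi$ we have $|\nabla F|^2=|\nabla P|^2+\chi^2\ge B+\chi^2$. This is at least $1/2$, because $\chi=1$ where $B\le1/2$.

For the final assertion, note that $z_k^0=1+\sum_{i<k}\sigma_i$. The hypothesis says that $\tau=0$ is fast for every $N$. Take $J=0$, replace $U_Z(z)$ by $-\int_0^z\varphi$, and place cells in all the intervals $[w_k,w_{k+1}]$. These intervals cover $[G,\infty)$, and the family of cells is locally finite. Steps 3 and 4 then apply unchanged. ∎

### Rescaling

Given a method (2) and a number $\nu>0$, apply Proposition 7 to the coefficients $\nu c_{kj}$. Put
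$$
f(x)=\nu\lambda^2F(x/\lambda),\qquad\lambda=C_0\nu/M.
$$
Started at $\lambda y_0$, the original method on $f$ produces $\lambda$ times the iterates on $F$. The Hessian of $f$ is $M$-Lipschitz, and
$$
\|\nabla^2f\|\le C_0\nu m,\qquad
f(\lambda y_0)-\inf f\le\frac{C_0^3\nu^3}{M^2}\Big(\frac Nm+m^4\Big),\qquad
|\nabla f|>\frac{C_0\nu^2}{2M}\ \text{ on }\Pi.\tag{16}
$$
Under the final hypothesis of Proposition 7, the term $N/m$ is absent.

### Proof of Theorem 2

Take $\nu=\sqrt{2M\varepsilon/C_0}$, so that $|\nabla f|>\varepsilon$ on $\Pi$. By (16), the instance belongs to $\mathcal F$ provided that
$$
m\le\frac\kappa{\sqrt{2C_0}},\qquad\frac Nm+m^4\le\frac n{(2C_0)^{3/2}}.
$$
Both conditions hold if $m=c_2\min\{\kappa,n^{1/4}\}$ and $N\le c_2nm$, for a small absolute constant $c_2$. The assumption $n,\kappa\ge C$ ensures $m\ge1$. By property 3, $\Pi$ contains the affine space in the theorem. ∎

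### Proof of Theorem 4(b)

Put $\theta_0=ch\ell$ with $c\le1$, so that $\theta_0\le1$. Let
$$
m=\lceil1/\theta_0\rceil\le2/\theta_0,\qquad\nu=4\theta_0^2/h.
$$
To compute $\sigma_k$, run the method on the line with constant gradient $-1$. For constant parameters, $v_{k+1}=h(1+\beta+\dots+\beta^k)$ with $\beta\ge1-\theta_0$. For Nesterov's schedule, $v_{k+1}=h(k+4)/4$. In both cases $v_k$ and $\gamma_k$ are nondecreasing, so
$$
\sigma_k\ge v_{k+1}\ge\frac h{4\theta_0}\qquad(k\ge m).
$$
Hence $\nu\sigma_k\ge1/m$ for $k\ge m$, and $1+\sum_{i<k}\nu\sigma_i\ge k/m$ for all $k$. The final assertion of Proposition 7 applies. By (16),
$$
\|\nabla^2f\|\le8C_0c\,\ell,\qquad f(x_0)-\inf f\le2^{10}C_0^3c^2\,\frac{\ell^2}{hM^2}.
$$
For a small absolute constant $c$, these quantities are at most $L$ and $\Delta$. All the points $x_k$ and $y_k$ lie on the line $\Pi$. On that line $|\nabla f|>\varepsilon_0:=C_0\nu^2/(2M)$, and $\varepsilon_0$ depends only on $L,M,\Delta,h$. ∎

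## 5. Scope

The bounds are dimension-free, and the tuning in Theorem 1 uses $L,M,\Delta$ and $\varepsilon$. The hard function in Theorem 2 is built from the coefficients of the method, so it does not conflict with the adaptive or randomized methods of [5–12]. The sign condition in (2) is used to make the scalar trajectories monotone. We make no claim about predetermined methods with some $c_{kj}<0$.

## References

1. B. Wen, X. Chen, T. K. Pong. Linear convergence of proximal gradient algorithm with extrapolation for a class of nonconvex nonsmooth minimization problems. *SIAM J. Optim.* 27 (2017). arXiv:1512.09302.
2. P. Ochs, Y. Chen, T. Brox, T. Pock. iPiano: inertial proximal algorithm for nonconvex optimization. *SIAM J. Imaging Sci.* 7 (2014).
3. S. Ghadimi, G. Lan. Accelerated gradient methods for nonconvex nonlinear and stochastic programming. *Math. Program.* 156 (2016).
4. D. Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438.
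5. Y. Carmon, J. C. Duchi, O. Hinder, A. Sidford. "Convex until proven guilty": dimension-free acceleration of gradient descent on non-convex functions. ICML 2017. arXiv:1705.02766.
6. C. Jin, P. Netrapalli, M. I. Jordan. Accelerated gradient descent escapes saddle points faster than gradient descent. COLT 2018. arXiv:1711.10456.
7. H. Li, Z. Lin. Restarted nonconvex accelerated gradient descent: no more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. *J. Mach. Learn. Res.* 24 (2023).
8. N. Marumo, A. Takeda. Parameter-free accelerated gradient descent for nonconvex minimization. *SIAM J. Optim.* 34 (2024). arXiv:2212.06410.
9. K. Ushiyama, S. Sato. A restart-free accelerated algorithm for nonconvex minimization: continuous- and discrete-time analysis. arXiv:2606.30050.
10. C. He, X. Jiang. Gradient descent achieves $\mathcal O(\varepsilon^{-7/4})$ convergence. arXiv:2611.31917.
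11. Y. Liu, Z. Zeng, J. Zhang. Near optimal pure stepsize adaptation acceleration for gradient descent on nonconvex optimization. arXiv:2611.33931.
12. J. Hermant, J.-F. Aujol, C. Dossal, L. Huang, A. Rondepierre, I. Waldspurger. Continuized Nesterov momentum achieves the $O(\varepsilon^{-7/4})$ complexity in smooth nonconvex optimization. arXiv:2602.05504.
13. K. Okamura, N. Marumo, A. Takeda. Heavy-ball differential equation achieves $O(\varepsilon^{-7/4})$ convergence for nonconvex functions. arXiv:2406.06100.
14. C. Cartis, N. I. M. Gould, Ph. L. Toint. On the complexity of steepest descent, Newton's and regularized Newton's methods for nonconvex unconstrained optimization problems. *SIAM J. Optim.* 20 (2010).
15. B. V. Chirikov. A universal instability of many-dimensional oscillator systems. *Phys. Rep.* 52 (1979).
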